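\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Nn}{\mathsf{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Berry--Esseen bounds for component counts]{The optimal Berry--Esseen exponent for the component count of Gaussian fields at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the number of connected components of an excursion set, or of a level set, of a smooth stationary Gaussian field in a cube of side $R$ in $\R^d$. We show that, after standardization, its Wasserstein and Kolmogorov distances to the normal law are $R^{-d/2+o(1)}$. This holds in every dimension $d\geq 2$ and at every level, the percolation threshold included. The fields covered include the Bargmann--Fock field and all Cauchy fields with integrable covariance, and for these the upper and lower bounds differ by a power of $\log R$. We also prove a local limit theorem. The proofs combine the Malliavin--Stein method with the supermodularity of the component count, and use neither arm estimates nor positive correlations. As an application, the mean density of components has a H\"older continuous derivative with respect to the level.
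\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent Smooth Gaussian fields serve as models in cosmology, medical imaging and quantum chaos, and they describe the local behavior of random real algebraic varieties. In all these settings, a basic statistic is the number $N_R$ of connected components of an excursion set $\{f\geq \ell\}$, or of a level set $\{f=\ell\}$, inside a cube of side $R$. This statistic is not local. Whether two nearby points belong to the same component can be decided arbitrarily far away, especially when $\ell$ is a percolation threshold.

The law of large numbers for $N_R$ is due to Nazarov and Sodin \cite{NS}. Beliaev, McAuley and Muirhead proved a central limit theorem for rapidly decaying covariances \cite{BMM2}, and showed that $R^{-d}\Var N_R$ converges when the covariance is integrable \cite{BMM3}. Related limit theorems concern Betti numbers \cite{HL}, the lattice free field \cite{MM} and the unbounded component \cite{CLSX}.

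The best rates of convergence known to us are those of McAuley \cite{McA}. For exponentially decaying covariances, he bounds the Kolmogorov distance by $CR^{-d/(4d+2)}\log R$, under a hypothesis on the decay of arm probabilities. That hypothesis is available when $|\ell|$ exceeds the percolation threshold $\ell_c$. At the critical level in the plane he obtains an unspecified polynomial rate. He also raises the question of whether the rate $R^{-d/2}$ of independent summands should hold for covariances decaying like $|x|^{-\beta}$, for all $\beta>d$.

We show that the exponent is indeed $d/2$, at all levels, for a class of fields in which every $\beta>d$ occurs. We use the Malliavin--Stein method \cite{NP}, which Bourguin and Dang \cite{BD} apply to correlated Wishart matrices. They use it to reduce the Wasserstein distance to sums built from second chaos kernels. They then dominate the non-stationary correlations in these sums by a nonnegative kernel that can be summed. Here a similar role is played by the second chaos kernel of the component count itself.

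Let $d\geq2$, and let $f$ be a centered, stationary, continuous Gaussian field on $\R^d$ with covariance $K(x)=\E[f(0)f(x)]$. We write $\widehat u(\lambda)=\int e^{-i\lambda\cdot x}u(x)\,dx$. The following two hypotheses are in force throughout.
\begin{enumerate}
\item[\textbf{(H.1)}] The covariance $K$ is integrable. We denote by $\varrho=\widehat K$ the spectral density.
\item[\textbf{(H.2)}] There are $r>0$ and an even, real Schwartz function $\vartheta$ such that $\varrho>0$ on $\{|\lambda|\leq r\}$ and $\varrho=\vartheta^2$ on $\{|\lambda|\geq r\}$.
\end{enumerate}
Under these hypotheses $f$ is almost surely $C^\infty$. No smoothness of $\varrho$ is required inside the ball, so $K$ may decay slowly and may change sign.

For $s>1$, let $\mathcal S_s$ be the Gelfand--Shilov class of functions $u$ such that, for some $c,C>0$,
\begin{equation}\label{gs}
|\partial^\alpha u(x)|\leq C^{|\alpha|+1}(|\alpha|!)^s e^{-c|x|^{1/s}}\qquad\text{for all }\alpha\text{ and }x.
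\end{equation}
Our bounds improve under a third hypothesis.
\begin{enumerate}
\item[\textbf{(H.3)}] The function $\vartheta$ belongs to $\mathcal S_s$ for some integer $s\geq2$.
\end{enumerate}

Fix $\ell\in\R$ and set $\Lambda=[-R/2,R/2]^d$. From now on, $N_R$ is the number of components contained in the interior of $\Lambda$, either of $\{f\geq\ell\}$ or of $\{f=\ell\}$. Every statement applies to both choices. Put
\[
\sigma_R^2=\Var N_R,\qquad \overline N_R=\frac{N_R-\E N_R}{\sigma_R},
\]
and let $Z$ be a standard normal variable. The Wasserstein and Kolmogorov distances $d_W$ and $d_K$ are recalled in Section \ref{secprelim}.

\begin{theorem}\label{thmBE}
For every $\ell\in\R$ and $\varepsilon>0$, there are $c,C>0$ such that, for all large $R$,
\[
cR^{-d/2}\leq d_W(\overline N_R,Z)\leq CR^{-d/2+\varepsilon},\qquad
cR^{-d/2}\leq d_K(\overline N_R,Z)\leq CR^{-d/2+\varepsilon}.
\]
Under \textbf{(H.3)}, the factor $R^\varepsilon$ can be replaced by $(\log R)^A$, where $A$ depends only on $d$ and $s$.
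\end{theorem}

\begin{example}
The Bargmann--Fock field, with $K(x)=e^{-|x|^2/2}$, satisfies all three hypotheses, since $\sqrt\varrho$ is a Gaussian function. In the plane we obtain the rate $R^{-1}(\log R)^A$ at all levels, and in particular for the number of nodal lines. The rate in \cite{McA} is $R^{-1/5}\log R$ for $\ell\neq0$. For $d\geq3$, Theorem \ref{thmBE} also covers the whole range $|\ell|\leq\ell_c$.
\end{example}

\begin{example}
For the Cauchy field $K(x)=(1+|x|^2)^{-\beta/2}$ with $\beta>d$, one has $\varrho(\lambda)=c|\lambda|^\mu\mathcal K_\mu(|\lambda|)$, where $\mu=(\beta-d)/2$ and $\mathcal K_\mu$ is the Macdonald function. In the right half-plane, $\mathcal K_\mu$ is holomorphic, has no zeros, and decays exponentially with the real part. By Cauchy's estimates, $\sqrt\varrho$ satisfies \eqref{gs} away from the origin. All three hypotheses therefore hold, and the rate is $R^{-d/2}(\log R)^A$ for every $\beta>d$.
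\end{example}

\begin{remark}
Theorem \ref{thmBE} determines the exponent, but we do not know whether the logarithmic factor can be removed. Our spectral hypotheses are also more restrictive than those of \cite{McA}. For instance, they exclude fields of finite smoothness and fields with $\int K=0$.
\end{remark}

\noindent The second result describes the probability of each value of the count.

\begin{theorem}\label{thmLLT}
For every $\ell\in\R$ and $\varepsilon>0$, there is $C>0$ such that, for all large $R$,
\[
\sup_{j\in\Z}\left|\PP(N_R=j)-\frac{1}{\sigma_R\sqrt{2\pi}}\exp\left(-\frac{(j-\E N_R)^2}{2\sigma_R^2}\right)\right|\leq CR^{-d+\varepsilon}.
\]
Under \textbf{(H.3)}, the factor $R^\varepsilon$ can be replaced by $(\log R)^A$.
\end{theorem}

\noindent Our estimates also apply to the Nazarov--Sodin density
\[
\nu(\ell)=\lim_{R\to\infty}R^{-d}\E N_R.
\]
For a class of planar fields, it was shown in \cite{BMM1} to be continuously differentiable, by means of a four-arm estimate.

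\begin{theorem}\label{thmreg}
For every $\varepsilon>0$, there is $C>0$ such that
\[
|\nu(\ell+t)+\nu(\ell-t)-2\nu(\ell)|\leq Ct^{2-\varepsilon}\qquad\text{for all }\ell\in\R,\ 0<t\leq1/2.
\]
In particular, $\nu$ is differentiable and $\nu'$ is H\"older continuous of every order less than one.
\end{theorem}

\begin{remark}
Several ingredients of the proofs come from earlier work. Lemma \ref{lemstein} is an $L^1$ variant of the bounds of Chatterjee \cite{Ch1,Ch2} and of Nourdin, Peccati and Reinert \cite{NPR}. It is obtained by integrating by parts a second time, as in \cite{BBNP}. Lemma \ref{lemAKN} adapts the cluster fluctuation estimate of Aizenman, Kesten and Newman \cite{AKN}; see also \cite{GGR,Hu}. Quantitative uniqueness arguments from percolation were combined with Stein's method in \cite{CS}. Lemma \ref{lemtoggle} extracts a sum of Bernoulli variables, a device used for cluster counts in \cite{PP}. What we add is the use of supermodularity to remove the absolute values from the Stein bound, so that the cancellation found in \cite{AKN} can be used in full.
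\end{remark}

\noindent Section \ref{secprelim} collects the background. Theorems \ref{thmBE} and \ref{thmLLT} are proved in Section \ref{secmain}, and Theorem \ref{thmreg} in Section \ref{secreg}. The lemmas on which these proofs rest are stated and proved in Section \ref{seclemmas}.

\section{Preliminaries}\label{secprelim}

\subsection{Overview of Malliavin calculus}\label{secmall}
Let $I$ be an ordered set with $n$ elements. For $v\in I$, let $X_v=(\xi_v,g_v)$, where $\xi_v$ is standard normal and $g_v$ is an arbitrary random element. Let $\zeta$ be a centered Gaussian vector in $\R^I$ with covariance $\Sigma$, and put $\kappa=\max_v\sum_w|\Sigma_{vw}|$. We assume that $\zeta$ and all the $\xi_v$ and $g_v$ are independent. The symbols $\E_\zeta$, $\Var_\zeta$ and $\Cov_\zeta$ refer to integration over $X$ with $\zeta\in\R^I$ held fixed, and $\partial_v=\partial/\partial\zeta_v$.

Let $D$ and $\mathcal L$ be the Malliavin derivative and the Ornstein--Uhlenbeck generator of $\zeta$. For smooth functions $G,H$ of $\zeta$ with bounded derivatives, integration by parts and Mehler's formula \cite[Chapter 2]{NP} give
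\begin{equation}\label{gausscov}
\Cov(G,H)=\E\langle DG,-D\mathcal L^{-1}H\rangle=\sum_v\E[\partial_vG\,\mathcal A_vH].
\end{equation}
Here, with $\E'$ denoting integration over an independent copy $\zeta'$,
\[
\mathcal A_vH(\zeta)=\sum_w\Sigma_{vw}\int_0^1\E'\big[(\partial_wH)(t\zeta+\sqrt{1-t^2}\,\zeta')\big]\,dt.
\]
Consequently,
\begin{equation}\label{gaussineq}
|\Cov(G,H)|\leq\kappa\,\max_v\norm{\partial_vG}_\infty\,\sup_\zeta\sum_w|\partial_wH(\zeta)|.
\end{equation}

For the variables $X_v$ we use the differences $\Delta_vG=G-\E_vG$, where $\E_v$ integrates out $X_v$. Let $\mathcal F_v=\sigma(\zeta,X_w:w\leq v)$. The operators $\Delta_w$ commute with each other and with $\E[\,\cdot\,|\mathcal F_v]$. Since the $\E[\Delta_vH|\mathcal F_v]$ are the martingale increments of $H$,
\begin{equation}\label{disccov}
\Cov_\zeta(G,H)=\sum_v\E_\zeta\big[\Delta_vG\;\E[\Delta_vH|\mathcal F_v]\big],
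\end{equation}
and therefore
\begin{equation}\label{discineq}
|\Cov_\zeta(G,H)|\leq\max_v\norm{\Delta_vG}_\infty\sum_w\E_\zeta|\Delta_wH|.
\end{equation}

Finally, let $G$ be a bounded measurable function of $(\xi+\zeta,g)$. Then $\E_\zeta G$ is smooth in $\zeta$ with bounded derivatives. Differentiating the Gaussian density gives
\begin{equation}\label{deriv}
\partial_v\E_\zeta G=\E_\zeta[\xi_vG]=\E_\zeta[\xi_v\Delta_vG],\qquad
\partial_v\partial_w\E_\zeta G=\E_\zeta\big[(\xi_v\xi_w-\one_{\{v=w\}})G\big].
\end{equation}
The last matrix is twice the second chaos kernel of $G$ in the variables $\xi$.

\subsection{Distances between random variables}
For an integrable random variable $Y$, the distances $d_K(Y,Z)$ and $d_W(Y,Z)$ are respectively the $L^\infty$ norm and the $L^1$ norm of $x\mapsto\PP(Y\leq x)-\PP(Z\leq x)$. Equivalently, $d_W(Y,Z)$ is the supremum of $|\E\phi(Y)-\E\phi(Z)|$ over $1$-Lipschitz functions $\phi$. Stein's method \cite[Lemma 2.4]{CGS} gives, for bounded $Y$,
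\begin{equation}\label{stein}
d_W(Y,Z)\leq2\sup\big\{|\E[Y\phi(Y)-\phi'(Y)]|:\phi'\text{ is $1$-Lipschitz}\big\}.
\end{equation}
Esseen's inequality states that, for every $T>0$,
\begin{equation}\label{esseen}
d_K(Y,Z)\leq C\int_{-T}^T\frac{|\E e^{itY}-e^{-t^2/2}|}{|t|}\,dt+\frac CT.
\end{equation}

\subsection{Component counts}\label{seccounts}
For a closed set $E\subset\Lambda$, let $b(E)$ be the number of its components that do not meet $\partial\Lambda$. For a continuous function $u$ on $\Lambda$, define
\[
\Nn(u)=b(\{u\geq\ell\})\qquad\text{or}\qquad \Nn(u)=b(\{u\geq\ell\})+b(\{u\leq\ell\}),
\]
according to whether we count excursion sets or level sets. We use the norm $\norm{u}_{C^2(E)}=\sup_E(|u|+|\nabla u|+\norm{\nabla^2u})$.

Call $u\in C^2(\Lambda)$ \emph{regular} if $|u-\ell|+|\nabla_Fu|>0$ on every closed face $F$ of $\Lambda$, including the vertices and $\Lambda$ itself. Here $\nabla_F$ is the gradient along $F$. Regular functions form an open set, on which $\Nn$ is locally constant by the isotopy lemma (see \cite{GM} and \cite[Section 2.1]{BMM3}).

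If $u$ is regular, the Jordan--Brouwer theorem shows that taking the outer boundary is a bijection from the interior components of $\{u\geq\ell\}$ and $\{u\leq\ell\}$ to the interior components of $\{u=\ell\}$. As $f$ is almost surely regular (Lemma \ref{lemstab}), we have $N_R=\Nn(f)$ in both cases.

Because $\varrho$ is positive on an open set, any finite family of distinct partial derivatives of $f$, evaluated at finitely many distinct points, is a non-degenerate Gaussian vector. By the Riemann--Lebesgue lemma, all derivatives of $K$ vanish at infinity. Hence, for each $\delta>0$,
\begin{equation}\label{nondeg}
\inf_{|x-y|\geq\delta}\det\Cov\big(f(x),\nabla f(x),f(y),\nabla f(y)\big)>0.
\end{equation}

We use two published moment bounds. First, for a smooth Gaussian field with non-degenerate jets, the number of critical points in a unit cube has finite moments of all orders \cite{GS}. Each component counted by $\Nn(f)$ contains its own local extremum, so this controls the moments of $N_R$. Second, suppose that $f$ is $C^3$, that $K$ is integrable, that the derivatives of $K$ up to order two vanish at infinity, and that the spectral support contains an open set. Then $R^{-d}\sigma_R^2$ has a finite limit \cite{BMM3}. Thus, for large $R$,
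\begin{equation}\label{moments}
\norm{N_R}_{L^4}\leq CR^d\quad\text{uniformly in $\ell$},\qquad\qquad\sigma_R^2\leq CR^d.
\end{equation}

\section{Proofs of main normal approximation results}\label{secmain}

\subsection{Proof of Theorem \ref{thmBE}}\label{secBE}
We first set up notation that is kept for the rest of the paper. After a dilation of space, we may assume that $r<\pi$. By Lemma \ref{lemdecomp}, we may then write
\begin{equation}\label{decomp}
f=\sum_{v\in\Z^d}\big((\xi_v+\zeta_v)h_v+g_v\big),\qquad g_v(x)=\int_{v+[0,1)^d}q(x-y)\,W(dy),
\end{equation}
where $h_v=h(\cdot-v)$. The functions $h$ and $q$ are Schwartz, and $h\geq0$. The $\xi_v$ are independent standard normal variables, $\zeta$ is a stationary Gaussian sequence with absolutely summable covariance, and $W$ is a white noise. These three objects are independent.

We choose two integers $L$ and $k$. In general, $L=\lceil R^{\varepsilon'}\rceil$ with $\varepsilon'>0$ arbitrarily small, and $k$ is a large constant depending on $\varepsilon'$. Under \textbf{(H.3)}, we take $k=\lceil\log R\rceil$ and $L=k^{2s}$.

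We write $x\lesssim y$ if $x\leq CL^ay$ for all large $R$, with an exponent $a$ depending only on $d$. For the upper bounds, it suffices to prove that both distances are $\lesssim R^{-d/2}$. A quantity is \emph{negligible} if it is $O(R^{-p})$ for every $p$. Note that $e^{-cL^2}$ is negligible.

A \emph{cell} is a nonempty intersection of $\Lambda$ with a closed cube of the grid $L^{-1}\Z^d$. Let $\Pc$ be the finite-dimensional space of functions in $C^2(\Lambda)$ that are polynomials of degree at most $L$ on each cell. Put
\[
U_v=v+[-2L,2L]^d,\qquad I=\{v\in\Z^d:U_v\cap\Lambda\neq\emptyset\},\qquad n=|I|\leq CR^d.
\]

\step{Step 1: Reduction to a piecewise polynomial field.}
Lemma \ref{lemapprox} provides approximations $h_v^*\geq0$ and $g_v^*$ of $h_v$ and $g_v$. They are supported in $U_v$, and their restrictions to $\Lambda$ lie in $\Pc$. Define
\begin{equation}\label{fstar}
f^*=\sum_{v\in I}\big((\xi_v+\zeta_v)h_v^*+g_v^*\big),\qquad N^*=\Nn(f^*).
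\end{equation}
Lemmas \ref{lemstab} and \ref{lemtoggle} give
\begin{equation}\label{close}
\PP(N_R\neq N^*)\leq CR^{-17d},\qquad\norm{N_R-N^*}_{L^2}\leq CR^{-2d},\qquad R^d\lesssim\Var N^*.
\end{equation}
In particular $R^d\lesssim\sigma_R^2$, and the standardized versions of $N_R$ and $N^*$ differ by $O(R^{-2d})$ in $L^2$.

\step{Step 2: Estimation of $d_W(\overline N_R,Z)$.}
Let $\Xi$ be a non-degenerate centered Gaussian vector in $\Pc$. For $\eta>0$ and $u\in\Pc$, put $\Nn_\eta(u)=\E\,\Nn(u+\eta\Xi)$. By Lemma \ref{lemtopo}(a), $\Nn$ is bounded on $\Pc$, so $\Nn_\eta$ is smooth with bounded derivatives.

We apply Lemma \ref{lemstein} to $F=\Nn_\eta(f^*)$. The parameter $\kappa$ is bounded independently of $R$. By Lemma \ref{lemtopo}(a) again, changing one variable $X_v$ changes $F$ by at most $B\lesssim1$. We claim that, uniformly in $\zeta$ and $\eta$,
\begin{equation}\label{claim}
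\sum_{v\neq w}\E_\zeta|\Delta_v\Delta_wF|\lesssim R^d.
\end{equation}

Let $\mathcal H_u$ be the Hessian of $\Nn_\eta$ at $u$, seen as a bilinear form on $\Pc$. By Lemma \ref{lemtopo}(b), $\mathcal H_u[\chi,\chi']\geq0$ whenever $\chi,\chi'\in\Pc$ are nonnegative and $\chi\chi'=0$. Suppose in addition that $y,y'\in\Pc$ satisfy $|y|\leq\chi$ and $|y'|\leq\chi'$. Then the four numbers $\mathcal H_u[\chi\pm y,\chi'\pm y']$ are nonnegative. Adding them in pairs gives
\begin{equation}\label{domination}
|\mathcal H_u[y,y']|\leq\mathcal H_u[\chi,\chi'].
\end{equation}

Consider the kernel
\[
M_{vw}=\partial_v\partial_w\E_\zeta F=\E_\zeta\,\mathcal H_{f^*}[h_v^*,h_w^*].
\]
It is nonnegative when $|v-w|_\infty>4L$. In the second formula of \eqref{deriv} we may replace $F$ by $\Delta_vF$, so $|M_{vw}|\leq2B$ for all $v,w$. Formula \eqref{deriv} and Lemma \ref{lemAKN}, applied conditionally on $\zeta$, $g$ and $\Xi$, give
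\[
\sum_{v,w}M_{vw}=\E_\zeta\Big[F\Big(\Big(\sum_v\xi_v\Big)^2-n\Big)\Big]\lesssim R^d.
\]
There are $\lesssim R^d$ pairs with $|v-w|_\infty\leq4L$. We conclude that
\begin{equation}\label{kernel}
\sum_{v,w}|M_{vw}|\lesssim R^d.
\end{equation}

We now dominate the terms of \eqref{claim} by this kernel. The pairs with $|v-w|_\infty\leq12L$ contribute $\lesssim R^d$, so let $|v-w|_\infty>12L$. By Lemma \ref{lemapprox}, $\sum_{v\in I}h_v^*\geq c_1$ on $\Lambda$, where $c_1=\widehat h(0)/2>0$. The function
\[
\chi_v=c_1^{-1}\sum_{v'\in I,\ |v'-v|_\infty\leq4L}h_{v'}^*
\]
is therefore at least $1$ on $U_v\cap\Lambda$. Moreover $\chi_v\chi_w=0$.

Let $Y_v=\xi_vh_v^*+g_v^*$, and let $Y_v'$ be an independent copy. These are centered Gaussian functions supported in $U_v$, and $\E\norm{Y_v}_\infty\leq C$. Following Maurey and Pisier \cite{Pi}, put $Y_v(\alpha)=Y_v\cos\alpha+Y_v'\sin\alpha$. For each $\alpha$, the derivative $\dot Y_v(\alpha)$ is independent of $Y_v(\alpha)$, and both have the law of $Y_v$.

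Let $f^*_{\alpha,\beta}$ be obtained from $f^*$ by replacing $Y_v$ and $Y_w$ with $Y_v(\alpha)$ and $Y_w(\beta)$. Then $\Delta_v\Delta_wF$ is the average over $(Y_v',Y_w')$ of
\[
\int_0^{\pi/2}\!\!\int_0^{\pi/2}\mathcal H_{f^*_{\alpha,\beta}}\big[\dot Y_v(\alpha),\dot Y_w(\beta)\big]\,d\alpha\,d\beta.
\]
Since $|\dot Y_v|\leq\norm{\dot Y_v}_\infty\chi_v$ on $\Lambda$, inequality \eqref{domination} and independence yield
\[
\E_\zeta|\Delta_v\Delta_wF|\leq C\,\E_\zeta\,\mathcal H_{f^*}[\chi_v,\chi_w]\leq C\sum_{|v'-v|_\infty\leq4L}\ \sum_{|w'-w|_\infty\leq4L}|M_{v'w'}|.
\]
Summing over $v,w$ and using \eqref{kernel} proves \eqref{claim}.

The quantity $\Theta$ of Lemma \ref{lemstein} contains the additional weights $(1+|\xi_v|)(1+|\xi_w|)$. These are at most $4L^2$ unless $\max(|\xi_v|,|\xi_w|)>L$. The contribution of that event is negligible, because $|\Delta_v\Delta_wF|\leq2B$. Hence $\Theta\lesssim R^d$, uniformly in $\eta$.

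Almost surely $f^*$ is regular, so $F\to N^*$ boundedly as $\eta\to0$. Lemma \ref{lemstein} and \eqref{close} now give
\begin{equation}\label{wass}
d_W(\overline N_R,Z)\lesssim\frac{R^d}{(\Var N^*)^{3/2}}+R^{-2d}\lesssim R^{-d/2}.
\end{equation}

\step{Step 3: Estimation of $d_K(\overline N_R,Z)$.}
Let $\varphi$ be the characteristic function of $\overline N_R$. By \eqref{wass},
\[
|\varphi(t)-e^{-t^2/2}|\lesssim|t|R^{-d/2}\qquad\text{for all }t\in\R.
\]
By Lemma \ref{lemtoggle}, \eqref{close} and \eqref{moments}, there is $a=a(d)>0$ such that
\[
|\varphi(t)|\leq\exp(-cL^{-a}t^2)+CR^{-17d}\qquad\text{for }|t|\leq\pi\sigma_R.
\]
We use the first bound for $|t|\leq L^{a+1}$ and the second one beyond that point, where the exponential terms are negligible. This gives
\begin{equation}\label{fourier}
\int_{-\pi\sigma_R}^{\pi\sigma_R}\Big(1+\frac1{|t|}\Big)\big|\varphi(t)-e^{-t^2/2}\big|\,dt\lesssim R^{-d/2}.
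\end{equation}
Taking $T=\pi\sigma_R$ in \eqref{esseen}, we get $d_K(\overline N_R,Z)\lesssim R^{-d/2}$.

\step{Step 4: Lower bounds.}
Since $N_R$ is an integer, the distribution function of $\overline N_R$ is constant on consecutive intervals of length $1/\sigma_R$. The normal density is bounded below on $[-1,1]$, so both distances are at least $c/\sigma_R$. By \eqref{moments}, this is at least $cR^{-d/2}$. \qed

\subsection{Proof of Theorem \ref{thmLLT}}
For $j\in\Z$ and $x=(j-\E N_R)/\sigma_R$, Fourier inversion gives
\[
\sigma_R\PP(N_R=j)=\frac1{2\pi}\int_{-\pi\sigma_R}^{\pi\sigma_R}e^{-itx}\varphi(t)\,dt,\qquad
\frac{e^{-x^2/2}}{\sqrt{2\pi}}=\frac1{2\pi}\int_\R e^{-itx}e^{-t^2/2}\,dt.
\]
The part of the last integral over $|t|>\pi\sigma_R$ is negligible. By \eqref{fourier}, the two expressions differ by $\lesssim R^{-d/2}$, uniformly in $j$. It remains to divide by $\sigma_R$ and to recall that $1/\sigma_R\lesssim R^{-d/2}$. \qed

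\section{Proof of the regularity result}\label{secreg}

\subsection{Proof of Theorem \ref{thmreg}}
We write $N_R(\ell)$ to display the level. All constants in this proof are independent of $\ell$.

Divide a cube of side $mR$ into $m^d$ cubes of side $R$. Consider a component of $\{f\geq\ell\}$ that is interior to the large cube but to none of the small ones. It meets the union of their boundaries. The maximum of $f$ on this intersection is attained at a critical point of the restriction of $f$ to a face of dimension less than $d$. The same holds for $\{f\leq\ell\}$, with the minimum. By the Kac--Rice formula, the mean number of such points is at most $Cm^dR^{d-1}$. Letting $m\to\infty$, we get
\begin{equation}\label{mean}
|R^{-d}\E N_R(\ell)-\nu(\ell)|\leq C/R.
\end{equation}

Let $\Psi(y)=\E\,\Nn\big(f^*+y\sum_{v\in I}h_v^*\big)$. By \eqref{deriv} and Lemma \ref{lemAKN}, $|\Psi''(y)|\lesssim R^d$ for all $y$. For $|y|\leq1$, Lemma \ref{lemapprox} allows us to apply Lemma \ref{lemstab} at the level $\ell-y\widehat h(0)$ to the function $f^*+y\big(\sum_vh_v^*-\widehat h(0)\big)$. It gives
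\[
\big|\Psi(y)-\E N_R\big(\ell-y\widehat h(0)\big)\big|\leq CR^{-2d}.
\]
Together with \eqref{mean}, this shows that for small $t$,
\[
|\nu(\ell+t)+\nu(\ell-t)-2\nu(\ell)|\leq CL^at^2+C/R.
\]
We take $R=t^{-2}$ and $\varepsilon'$ small. Since $\nu$ is bounded, the stated inequality follows. The last assertion is the classical characterization of H\"older spaces by second differences. \qed

\section{Technical Lemmas}\label{seclemmas}

\noindent The lemmas are arranged according to the steps of Subsection \ref{secBE}, whose notation they share.

\subsection{Lemmas related to the reduction in Step 1}

\begin{lemma}\label{lemdecomp}
If $r<\pi$, then $f$ has the law of a field of the form \eqref{decomp}. Moreover $h(0)>0$, $\sum_vh_v=\widehat h(0)>0$, and $\widehat q$ is not identically zero. One has $h=\gamma^2$, where $\gamma$ and $q$ are real Schwartz functions that belong to $\mathcal S_s$ under \textbf{(H.3)}.
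\end{lemma}

\begin{proof}
By continuity, $\varrho>0$ on a closed ball of some radius $r'\in(r,\pi)$. Choose an even bump function $\widehat\gamma\geq0$ that is positive exactly on $\{|\lambda|<r'/2\}$. Then $h=\gamma^2$ satisfies $h(0)>0$, and $\widehat h$ is positive on $\{|\lambda|<r'\}$ and zero elsewhere. Multiplying $\gamma$ by a small constant, we arrange that $\widehat h^2\leq\varrho/2$.

Choose a smooth even function $\omega$ with values in $[0,1]$, equal to $0$ near $\{|\lambda|\leq r\}$ and to $1$ near $\{|\lambda|\geq r'\}$. Set
\[
m=(1-\omega^2)\big(\varrho/\widehat h^2-1\big),\qquad\widehat q=\omega\,\vartheta\,\big(1-\widehat h^2/\varrho\big)^{1/2},
\]
with $m=0$ and $\widehat q=\vartheta$ for $|\lambda|\geq r'$. Then $m\geq0$, the function $\widehat q$ is even, real, nonzero and Schwartz, and
\[
\varrho=(1+m)\widehat h^2+\widehat q^{\,2}.
\]

Let $\zeta$ have spectral density $m$ on $[-\pi,\pi]^d$. We have $m=\varrho\,\widehat m_1-\widehat m_2$ for two Schwartz functions $m_1,m_2$. The covariance of $\zeta$ is thus the restriction of $K*m_1-m_2$ to $\Z^d$, which is absolutely summable by \textbf{(H.1)}.

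Poisson summation gives $\sum_vh(x-v)e^{iv\cdot\lambda}=\widehat h(\lambda)e^{ix\cdot\lambda}$ for $\lambda\in[-\pi,\pi]^d$. Hence $\sum_vh_v=\widehat h(0)$, and the field $\sum_v(\xi_v+\zeta_v)h_v$ is stationary with spectral density $(1+m)\widehat h^2$. The field $\sum_vg_v=q*W$ has spectral density $\widehat q^{\,2}$. This proves \eqref{decomp}.

Under \textbf{(H.3)}, take $\widehat\gamma$ and $\omega$ in the Gevrey class of order $s$. That class is stable under products and under composition with analytic functions, so $\widehat\gamma,\widehat q\in\mathcal S_s$. Finally, $\mathcal S_s$ is invariant under the Fourier transform.
\end{proof}

\begin{lemma}\label{lemapprox}
There are deterministic functions $h_v^*\geq0$ and linear images $g_v^*$ of $g_v$ with the following properties. They are $C^2$, they are supported in $U_v$, and their restrictions to $\Lambda$ belong to $\Pc$. For large $R$, each of
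\[
\norm{h_v^*-h_v}_{C^2(\R^d)},\quad\E\norm{g_v^*-g_v}_{C^2(\R^d)},\quad\Big\lVert\sum_{v\in I}h_v^*-\widehat h(0)\Big\rVert_{C^2(\Lambda)},\quad\E\norm{f^*-f}_{C^2(\Lambda)}
\]
is at most $R^{-40d}$.
\end{lemma}

\begin{proof}
Let $\psi$ be the tensor product cubic B-spline. It is $C^2$, is supported in $[-2,2]^d$, and is a polynomial of degree at most $3d$ on each unit lattice cube. Its integer translates sum to $1$. For a smooth function $u$, let $P_yu$ be its Taylor polynomial of degree $k$ at $y$, and put
\[
Tu=\sum_{y\in L^{-1}\Z^d\cap[-L,L]^d}\psi\big(L(\cdot-y)\big)\,P_yu.
\]
By Taylor's formula,
\begin{equation}\label{taylor}
\norm{u-Tu}_{C^2(\R^d)}\leq CL^2\Big(\Big(\frac{2d}L\Big)^{k-1}\max_{|\alpha|=k+1}\norm{\partial^\alpha u}_\infty+\norm{u}_{C^2(\{|x|_\infty\geq L-1\})}\Big).
\end{equation}
Define $h_0^*=(T\gamma)^2$ and $g_0^*=Tg_0$, and define $h_v^*$ and $g_v^*$ by translating this construction. The degrees are at most $2(k+3d)\leq L$.

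We have $\Var\partial^\alpha g_0(x)\leq\sup_{y\in[0,1]^d}|\partial^\alpha q(x-y)|^2$. By the Sobolev inequality, the expected suprema of the $|\partial^\alpha g_0|$ over unit cubes therefore obey Schwartz bounds. Under \textbf{(H.3)} they obey bounds of the form \eqref{gs}.

It follows that, for $u=\gamma$ and for $u=g_0$, the expectation of the right side of \eqref{taylor} is $O(R^{-50d})$. In the general case, this holds once $k$ is large enough. Under \textbf{(H.3)}, the two terms in the parentheses have expectations at most $CL^2(Ck^s/L)^k$ and $Ce^{-cL^{1/s}}$, which are negligible since $L=k^{2s}$.

Finally, sum these errors over the $O(R^d)$ indices in $I$. The indices outside $I$ are at distance at least $2L$ from $\Lambda$, so their total contribution is negligible.
\end{proof}

\begin{lemma}\label{lemtopo}
The following statements hold uniformly in $\ell$.
\begin{enumerate}
\item[(a)] For $u\in\Pc$, the intersection of $\{u\geq\ell\}$ or $\{u\leq\ell\}$ with a cell has at most $CL^d$ components. Consequently $\Nn(u)\lesssim R^d$. If $u,u'\in\Pc$ agree outside some $U_v$, then $|\Nn(u)-\Nn(u')|\lesssim1$.
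\item[(b)] If $u,\chi,\chi'\in\Pc$ with $\chi,\chi'\geq0$ and $\chi\chi'=0$, then
\[
\Nn(u+\chi+\chi')+\Nn(u)\geq\Nn(u+\chi)+\Nn(u+\chi').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A subset of $\R^d$ defined by polynomial inequalities $p_i\geq0$ whose degrees sum to $D$ has at most $(D+2)^d$ components \cite[Theorem 3]{Mi}. This gives the first two claims. For the third, the components that avoid $U_v$ are the same for $u$ and $u'$, and $U_v$ meets $\lesssim1$ cells.

(b) Let $b_0$ denote the number of components. Given compact semialgebraic sets $E$ and $E'$, form a bipartite multigraph as follows. Its vertices are the components of $E$ and those of $E'$, and its edges are the components of $E\cap E'$. The components of this graph correspond to those of $E\cup E'$. A graph has at least as many components as vertices minus edges, so
\[
b_0(E\cup E')+b_0(E\cap E')\geq b_0(E)+b_0(E').
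\]
As $\partial\Lambda$ is connected, $b(E)=b_0(E\cup\partial\Lambda)-1$, and hence $b$ satisfies the same inequality. The maximum and the minimum of $u+\chi$ and $u+\chi'$ are $u+\chi+\chi'$ and $u$. Applying the inequality to their superlevel sets, and to their sublevel sets, proves (b).
\end{proof}

\begin{lemma}\label{lemstab}
For large $R$, the fields $f$ and $f^*$ are almost surely regular. If $u$ is a random element of $\Pc$ with $\E\norm{u-f}_{C^2(\Lambda)}\leq2R^{-40d}$, then, uniformly in $\ell$,
\[
\PP(\Nn(u)\neq N_R)\leq CR^{-17d},\qquad\norm{\Nn(u)-N_R}_{L^2}\leq CR^{-2d}.
\]
\end{lemma}

\begin{proof}
Let $H\geq1$ and $0<\tau<1$, and let $F$ be a face of dimension $j$. Suppose that $\norm{f}_{C^2(\Lambda)}\leq H$ and that $|f-\ell|+|\nabla_Ff|\leq\tau$ somewhere on $F$. Then this quantity is at most $CH\tau$ at some point of a fixed $\tau$-net of $F$. Since $(f(x),\nabla_Ff(x))$ has a bounded density, the probability of this event is at most
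\[
C(R/\tau)^j(H\tau)^{j+1}\leq C\tau R^dH^{d+1}.
\]
Letting $\tau\to0$ and then $H\to\infty$ shows that $f$ is almost surely regular. The argument also applies to $f^*$, because by Lemma \ref{lemapprox} the covariances of $(f^*,\nabla f^*)$ are uniformly close on $\Lambda$ to those of $(f,\nabla f)$.

Now take $H=R$ and $\tau=R^{-20d}$. By Gaussian concentration, $\PP(\norm{f}_{C^2(\Lambda)}>R)$ is negligible. By Markov's inequality, $\PP(\norm{u-f}_{C^2(\Lambda)}\geq\tau)\leq2R^{-20d}$. Outside an event of probability $CR^{-17d}$, every function on the segment from $f$ to $u$ is therefore regular, and so $\Nn(u)=\Nn(f)$.

By \eqref{moments} and Lemma \ref{lemtopo}(a), $\norm{\Nn(u)-N_R}_{L^4}\leq CR^{2d}$. The $L^2$ bound follows from H\"older's inequality.
\end{proof}

\subsection{Lemmas related to the Wasserstein bound in Step 2}

\begin{lemma}\label{lemstein}
In the setting of Subsection \ref{secmall}, let $F$ be a bounded measurable function of $(\xi+\zeta,g)$, with variance $\sigma^2>0$. Suppose that changing one $X_v$ changes $F$ by at most $B$. Put
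\[
\Theta=nB+\sup_{\zeta\in\R^I}\sum_{v\neq w}\E_\zeta\big[(1+|\xi_v|)(1+|\xi_w|)\,|\Delta_v\Delta_wF|\big].
\]
Then, for a universal constant $C$,
\[
d_W\Big(\frac{F-\E F}{\sigma},Z\Big)\leq C(1+\kappa)^2\,\frac{B^2\Theta}{\sigma^3}.
\]
\end{lemma}

\begin{proof}
Let $\phi'$ be $1$-Lipschitz. By \eqref{stein} and scaling, it is enough to show that
\begin{equation}\label{goal}
|\Cov(F,\phi(F))-\sigma^2\E\phi'(F)|\leq C(1+\kappa)^2B^2\Theta.
\end{equation}
Write $M=\E_\zeta F$, $V=\Var_\zeta F$ and $\Phi=\E_\zeta\phi'(F)$. Taylor's formula gives
\begin{equation}\label{chain}
|\Delta_v\phi(F)-\phi'(F)\Delta_vF|\leq B^2,\qquad|\Delta_v\phi'(F)|\leq B.
\end{equation}

\step{Step 1: The covariance at fixed $\zeta$.}
Let $\Gamma=\sum_v\Delta_vF\;\E[\Delta_vF|\mathcal F_v]$. By \eqref{disccov} and \eqref{chain}, we have $\E_\zeta\Gamma=V$ and
\[
|\Cov_\zeta(F,\phi(F))-\E_\zeta[\phi'(F)\Gamma]|\leq nB^3.
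\]
For bounded $G$ and $H$, resampling $X_w$ shows that
\[
\E_\zeta|\Delta_w(GH)|\leq2\norm{G}_\infty\E_\zeta|\Delta_wH|+2\norm{H}_\infty\E_\zeta|\Delta_wG|.
\]
Since $\Delta_w$ commutes with the conditional expectations and $\Delta_v\Delta_v=\Delta_v$, it follows that $\sum_w\E_\zeta|\Delta_w\Gamma|\leq4B\Theta$. Applying \eqref{discineq} to $\phi'(F)$ and $\Gamma$, we obtain
\begin{equation}\label{s1}
|\Cov_\zeta(F,\phi(F))-\Phi V|\leq CB^2\Theta.
\end{equation}

\step{Step 2: Derivatives in $\zeta$.}
For $v\neq w$, \eqref{deriv} gives $\partial_v\partial_wM=\E_\zeta[\xi_v\xi_w\Delta_v\Delta_wF]$. It also gives $|\partial_v^2M|\leq2B$. Hence
\begin{equation}\label{s2}
|\partial_vM|\leq B,\qquad|\partial_v\Phi|\leq B,\qquad\sum_{v,w}|\partial_v\partial_wM|\leq2\Theta.
\end{equation}
By \eqref{deriv} and \eqref{chain},
\[
|\partial_v\E_\zeta\phi(F)-\Phi\,\partial_vM|\leq B^2+|\Cov_\zeta(\phi'(F),\xi_v\Delta_vF)|.
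\]
We bound the covariance by \eqref{discineq} and sum over $v$, which yields
\begin{equation}\label{s3}
\sum_v|\partial_v\E_\zeta\phi(F)-\Phi\,\partial_vM|\leq CB\Theta.
\end{equation}
For the particular function $\phi(x)=x^2/2$, this reads $\sum_v|\partial_vV|\leq CB\Theta$.

\step{Step 3: Integration over $\zeta$.}
Let $\Gamma'=\langle DM,-D\mathcal L^{-1}M\rangle=\sum_v\partial_vM\,\mathcal A_vM$, so that $\E\Gamma'=\Var M$. From \eqref{s2} we get
\[
|\mathcal A_vM|\leq\kappa B,\qquad\sum_{v,w}|\partial_w\mathcal A_vM|\leq2\kappa\Theta,\qquad\sum_w|\partial_w\Gamma'|\leq4\kappa B\Theta.
\]
By \eqref{gausscov} and \eqref{s3},
\[
|\Cov(\E_\zeta\phi(F),M)-\E[\Phi\Gamma']|\leq C\kappa B^2\Theta.
\]
Adding the expectation of \eqref{s1} gives
\[
|\Cov(F,\phi(F))-\E[\Phi(V+\Gamma')]|\leq C(1+\kappa)B^2\Theta.
\]
Finally, $\E[V+\Gamma']=\sigma^2$, and \eqref{gaussineq} shows that $|\Cov(\Phi,V+\Gamma')|\leq C\kappa(1+\kappa)B^2\Theta$. This proves \eqref{goal}.
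\end{proof}

\begin{lemma}\label{lemAKN}
Let $u_0\in\Pc$ be deterministic and let $u=u_0+\sum_{v\in I}\xi_vh_v^*$. For $J\subset I$, write $S_J=\sum_{v\in J}\xi_v$. Then, uniformly in $u_0$ and $\ell$,
\[
\big|\E\big[\Nn(u)(S_I^2-n)\big]\big|\lesssim R^d.
\]
\end{lemma}

\begin{proof}
We treat $b(\{u\geq\ell\})$. The proof for $b(\{u\leq\ell\})$ is identical.

For $E\subset\Lambda$, let $\mathcal U(E)$ be the union of the cells that meet $E$. It is a neighborhood of $E$ in $\Lambda$. Let $J(E)=\{v\in I:U_v\cap\mathcal U(E)\neq\emptyset\}$. The restriction of $u$ to $\mathcal U(E)$ depends only on $(\xi_v)_{v\in J(E)}$.

For $J\subset I$, let $N_J$ be the number of counted components $E$ with $J(E)=J$. Changing variables with indices outside $J$ does not alter $u$ near such a component. Hence $N_J$ is a function of $(\xi_v)_{v\in J}$ alone, and independence gives
\[
\E[N_J(S_I^2-n)]=\E[N_J(S_J^2-|J|)].
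\]
Summing over $J$, we obtain
\begin{equation}\label{sumcomp}
\E\big[b(\{u\geq\ell\})(S_I^2-n)\big]=\E\sum_E\big(S_{J(E)}^2-|J(E)|\big),
\end{equation}
where $E$ ranges over the counted components. There are $\lesssim R^d$ cells. Each of them meets $\lesssim1$ sets $U_v$ and, by Lemma \ref{lemtopo}(a), $\lesssim1$ components. So, deterministically,
\begin{equation}\label{volume}
\sum_E|J(E)|\lesssim R^d.
\end{equation}

To control $S_{J(E)}$, we explore the components. Fix a cell $Q$ and an integer $j\leq CL^d$. Reveal the $\xi_v$ for which $U_v$ meets $Q$, which determines $u$ on $Q$. Order the components of $\{u\geq\ell\}\cap Q$ by their lexicographically smallest points. Let $E_0$ be the $j$-th one, and stop if there is none. Given $E_i$, reveal the remaining variables indexed by $J(E_i)$, and let $E_{i+1}$ be the component of $\{u\geq\ell\}\cap\mathcal U(E_i)$ that contains $E_i$.

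Eventually $\mathcal U(E_{i+1})=\mathcal U(E_i)$. At that time $E=E_{i+1}$ is connected, and it is open and closed in $\{u\geq\ell\}$. It is thus a component, and the set of revealed indices is exactly $J(E)$. Every component arises in this way from some pair $(Q,j)$.

Reveal the variables one at a time, using the order of $I$ within each stage, and reveal all the remaining ones after stopping. Each index is then a function of the values seen before it. The values, in their order of discovery, are therefore independent standard normal variables. The sum $S_{J(E)}$ is the sum of the first $|J(E)|$ of them.

The sum of the first $m$ values exceeds $L\sqrt m$ in absolute value with probability at most $2e^{-L^2/2}$. We take a union bound over $m\leq n$ and over $(Q,j)$. Outside an event of negligible probability, $S_{J(E)}^2\leq L^2|J(E)|$ for every component $E$. On the exceptional event we use $S_{J(E)}^2\leq|J(E)|\sum_{v\in I}\xi_v^2$. By \eqref{volume} and the Cauchy--Schwarz inequality, its contribution to \eqref{sumcomp} is negligible. The lemma now follows from \eqref{sumcomp} and \eqref{volume}.
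\end{proof}

\subsection{A lemma related to Step 3 and to Theorem \ref{thmLLT}}

\begin{lemma}\label{lemtoggle}
There are $a=a(d)$ and $c,C>0$ such that, for large $R$, one has $\Var N^*\geq cL^{-a}R^d$ and
\[
|\E e^{itN^*}|\leq\exp\big(-cL^{-a}R^dt^2\big)+CR^{-17d}\qquad\text{for }|t|\leq\pi.
\]
\end{lemma}

\begin{proof}
We find many places at which a small component can be created with no other change of topology. Put $z=\xi+\zeta$ and $\tau=L^{-3d-3}$. Let $S$ be the set of $v\in10L\Z^d$ such that $U_v$ lies in the interior of $\Lambda$. Then $|S|\geq c(R/L)^d$. The restriction of $f^*$ to $U_v$ depends only on the $(z_w,g_w)$ with $|w-v|_\infty\leq4L$. These sets of indices are disjoint for distinct $v\in S$.

\step{Step 1: Active sites.}
There are constants $\delta\in(0,1)$ and $c_0,C_0>0$ such that, for large $R$, we have $\norm{h_v^*}_{C^2(\R^d)}\leq C_0$ and $h_v^*\geq c_0$ on the ball $B_v=\{|x-v|\leq\delta\}$. Fix $H$ with $H\delta^2/4>C_0+c_0$, and put
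\[
P_v(x)=\ell-H|x-v|^2,\qquad u_{v,y}=f^*+(y-z_v)h_v^*.
\]
The function $u_{v,y}$ does not depend on $z_v$. Let $\mathcal E_v$ be the event that $\norm{u_{v,0}-P_v}_{C^2(B_v)}\leq c_0/2$.

On $\mathcal E_v$, for every $|y|\leq1$, the function $u_{v,y}$ is strictly concave on $B_v$ and is smaller than $\ell$ on the shell $\delta/2\leq|x-v|\leq\delta$. Its maximum over $B_v$ is continuous and strictly increasing in $y$. This maximum is at most $\ell$ for $y=-1/2$ and at least $\ell$ for $y=1/2$. It therefore equals $\ell$ at a unique $y_v\in[-1/2,1/2]$. Let $T_v=[y_v-\tau,y_v+\tau]$.

Call $v\in S$ \emph{good} if $\mathcal E_v$ holds and $|u_{v,y}-\ell|+|\nabla u_{v,y}|>0$ on $U_v\setminus B_v$ for all $y\in T_v$. This property does not depend on $z_v$. Call $v$ \emph{active} if it is good and $z_v\in T_v$.

\step{Step 2: A site is active with probability at least $c\tau$.}
The Cameron--Martin space of $q*W$ contains every real function whose Fourier transform is smooth and compactly supported in $\{\widehat q\neq0\}$. These functions are dense in $C^2(B_0)$, because a compactly supported distribution whose Fourier transform vanishes on an open set is zero. The law of $f-z_0h_0$, which has $q*W$ as an independent summand, therefore has full support in $C^2(B_0)$.

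By $\Z^d$-stationarity and Lemma \ref{lemapprox}, it follows that $\PP(\mathcal E_v,\ |\zeta_v|\leq C)\geq c$ for suitable constants, uniformly in $v\in S$ and in large $R$. The variable $\xi_v$ is independent of $(u_{v,0},\zeta_v)$, so
\begin{equation}\label{lowerprob}
\PP(\mathcal E_v,\ z_v\in T_v)\geq c\tau.
\end{equation}

Suppose that the event in \eqref{lowerprob} occurs and that $v$ is not good. Then $|f^*-\ell|+|\nabla f^*|\leq2C_0\tau$ at two points. One is the maximum point of $u_{v,y_v}$ in $B_v$, which is within $\delta/2$ of $v$. The other lies in $U_v\setminus B_v$.

By Gaussian concentration, $\norm{f^*}_{C^2(U_v)}\leq L$ outside an event of probability $Ce^{-cL^2}$. When this bound holds, $|f^*-\ell|+|\nabla f^*|\leq CL\tau$ at two points of fixed $\tau$-nets of $B_v$ and $U_v$, at distance at least $\delta/4$ from each other. By \eqref{nondeg} and Lemma \ref{lemapprox}, the joint density of $(f^*,\nabla f^*)$ at two such points is uniformly bounded. The probability of this scenario is thus at most
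\[
C\tau^{-d}(L/\tau)^d(L\tau)^{2d+2}+Ce^{-cL^2}\leq C\tau/L.
\]
Comparing with \eqref{lowerprob}, we get $\PP(v\text{ is active})\geq c_2\tau$ for some $c_2>0$.

\step{Step 3: There are many active sites.}
Let $p_v(\zeta)$ be the probability that $v$ is active when $\zeta$ is fixed. By \eqref{deriv}, $|\partial_wp_v|\leq1$, and this derivative vanishes unless $|w-v|_\infty\leq4L$. Hence $\sum_{v\in S}p_v$ is $\sqrt n$-Lipschitz. Its mean is at least $m=c_2\tau|S|$, and $R^d\lesssim m$.

The covariance matrix of $\zeta$ has bounded operator norm. By Gaussian concentration, $\sum_vp_v\geq m/2$ outside an event of probability $e^{-cm^2/n}$. Given $\zeta$, the sites are active independently of each other, so Hoeffding's inequality applies. It follows that the event
\[
\Omega_0=\big\{\text{at least $m/4$ sites are active, and }\max_{v\in S}|\zeta_v|\leq L\big\}
\]
has a complement of negligible probability.

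\step{Step 4: The Bernoulli sum.}
Let $\mathcal G$ be generated by $\zeta$, by $g$, by the set of active sites, and by the values $z_w$ at all indices that are not active sites. Then $\Omega_0\in\mathcal G$. Given $\mathcal G$, the variables $z_v$ at the active sites are independent, and $z_v$ has the law $N(\zeta_v,1)$ conditioned to $T_v$. Since $L\tau\to0$, on $\Omega_0$ each event $\{z_v\geq y_v\}$ has conditional probability in $[1/3,2/3]$.

Let $v$ be active, and let $y$ vary in $T_v$. Inside $B_v$, the set $\{u_{v,y}\geq\ell\}$ is empty for $y<y_v$. For $y\geq y_v$, it is a nonempty convex set that avoids $\partial B_v$. In both cases $\{u_{v,y}\leq\ell\}\cap B_v$ is connected and contains $\partial B_v$, because $d\geq2$.

Outside $B_v$, consider the $C^1$ vector field $-h_v^*\nabla u_{v,y}/|\nabla u_{v,y}|^2$, multiplied by a cutoff that localizes it near $\{u_{v,y}=\ell\}\cap(U_v\setminus B_v)$. It is well defined because $v$ is good. Its flow in $y$ is supported in $U_v\setminus B_v$, and it carries the superlevel and sublevel sets outside $B_v$ for one value of $y$ onto those for any other.

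Moving the active variables one at a time, we conclude that
\[
N^*=N_0+\sum_{v\text{ active}}\one_{\{z_v\geq y_v\}},
\]
where $N_0$ is $\mathcal G$-measurable. On $\Omega_0$, this gives $\Var(N^*|\mathcal G)\geq cm$, as well as $|\E[e^{itN^*}|\mathcal G]|\leq e^{-cmt^2}$ for $|t|\leq\pi$. Taking expectations proves both assertions.
\end{proof}

\end{document}
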